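\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Hyperbolic spaces embed in the optimal number of trees\\
with bounded additive error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every geodesic Gromov hyperbolic space of asymptotic dimension at most
$n$, where $n\ge1$, embeds in an $\ell^1$-product of $n$ simplicial
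trees so that all distances are preserved up to a bounded additive
error. The space need not be visual or proper, and the number of trees
is optimal. We also prove that $\asdim X=\cdim\partial X+1$ for every
visual geodesic hyperbolic space. For spaces of bounded growth, trees of
bounded valence give multiplicative distortion arbitrarily close to $1$,
and in general they cannot give distortion $1$.
\end{abstract}

\section{Introduction}

Products of trees carry the $\ell^1$-metric, and edges of simplicial
trees have length $1$. A map $f$ between metric spaces is a \emph{roughly
isometric embedding} if $|d(f(x),f(y))-d(x,y)|$ is bounded. It is a
\emph{rough isometry} if, in addition, the target lies in a bounded
neighbourhood of its image.

\subsection*{Previous results}

Buyalo \cite{Bu} proved that a visual hyperbolic space $X$ whose boundary
has finite capacity dimension embeds quasi-isometrically in a product of
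$\cdim\partial X+1$ trees. The strongest later results that I know of are
the following.

\emph{The number of trees.} At least $\asdim X$ trees are needed. For
cobounded proper geodesic hyperbolic spaces, Buyalo and Lebedeva
\cite{BL} proved $\asdim X=\cdim\partial X+1=\dim\partial X+1$, so
Buyalo's number is optimal for them. For general geodesic hyperbolic
spaces, Mackay and Sisto \cite{MS} proved $\cdim\partial X\le\asdim X$.
After attaching rays to make the space visual, this gives an embedding in
$\asdim X+1$ trees; see Hume \cite{Hu} and Petyt \cite{Pe}. This leaves a
gap of one. For proper visual spaces, the recent paper \cite{MT} gives
the bounds $\dim\partial X+1\le\asdim X\le\cdim\partial X+1$.

\emph{The target.} Buyalo, Dranishnikov and Schroeder \cite{BDS} showed
that the trees in Buyalo's theorem can be taken binary when $\partial X$
is doubling. Petyt \cite{Pe} showed that geodesic hyperbolic spaces of
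finite asymptotic dimension have quasimedian quasi-isometric embeddings
in finite products of trees, and are quasi-isometric to
finite-dimensional CAT(0) cube complexes. For hyperbolic groups the last
statement is due to Haglund and Wise \cite{HW}.

\emph{The distortion.} All these embeddings have a multiplicative error.
A purely additive error was known in special cases. Kerr \cite{Ke} proved
that every quasi-tree is roughly isometric to a simplicial tree.
Chatterji and Dru\c tu \cite{CD} proved that real hyperbolic space embeds
isometrically, with cobounded image, in a median space. They also showed
that complex hyperbolic space has no isometric embedding in a median
space.

\subsection*{New results}

We close the gap in the number of trees and remove the multiplicative
error.

\begin{mainthm}\label{A}
Let $X$ be a geodesic hyperbolic space and let $n\ge1$. The following are
equivalent.
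\begin{enumerate}
\item[(1)] $\asdim X\le n$.
\item[(2)] $X$ embeds quasi-isometrically in a product of $n$ metric
trees.
\item[(3)] There are simplicial trees $T_1,\dots,T_n$, maps
$f_a\colon X\to T_a$ and a constant $C$ such that
\[
\Bigl|\,d(x,y)-\sum_{a=1}^n d(f_a(x),f_a(y))\Bigr|\le C
\qquad\text{for all }x,y\in X.
\]
\item[(4)] $X$ is roughly isometric to the $1$-skeleton of a CAT(0) cube
complex of dimension at most $n$.
\end{enumerate}
\end{mainthm}

For example, (3) and (4) hold with $n=\dim\partial G+1$ for every word
metric on every infinite hyperbolic group $G$. They also hold for every
rank one symmetric space of noncompact type and real dimension $n$. The
maps are not claimed to be equivariant.

The next theorem gives the additive conclusion under exactly Buyalo's
hypotheses. It also shows that his number of trees is optimal for each
visual geodesic space.

\begin{mainthm}\label{B}
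Let $X$ be a visual hyperbolic space, not necessarily geodesic.
\begin{enumerate}
\item[(i)] If $\cdim\partial X<\infty$, then $X$ embeds roughly
isometrically in a product of $\cdim\partial X+1$ simplicial trees.
\item[(ii)] If $X$ is geodesic, then $\asdim X=\cdim\partial X+1$. Both
sides may be infinite.
\end{enumerate}
\end{mainthm}

Finally, we find the best distortion that trees of bounded valence allow.
A space has \emph{bounded growth at some scale} if, for some $R_0>r_0>0$,
every ball of radius $R_0$ is covered by a bounded number of balls of
radius $r_0$.

\begin{mainthm}\label{C}
\begin{enumerate}
\item[(i)] Let $X$ be hyperbolic and let $n\ge1$. Suppose that either $X$
is geodesic, has bounded growth at some scale and $\asdim X\le n$, or $X$
is visual, $\partial X$ is doubling and $\cdim\partial X\le n-1$. Then
for every $\eps>0$ there are a regular tree $T$ of finite valence, a map
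$f\colon X\to T^n$ and a constant $C$ such that
\[
(1-\eps)\,d(x,y)-C\le d(f(x),f(y))\le d(x,y)+C
\qquad\text{for all }x,y\in X.
\]
\item[(ii)] A proper geodesic hyperbolic space with $\dim\partial X\ge1$
has no roughly isometric embedding in a finite product of locally finite
simplicial trees.
\end{enumerate}
\end{mainthm}

After multiplying the metric of $X$ by a constant depending on $\eps$,
the tree in (i) can be taken binary. So (i) strengthens the embedding
theorem of \cite{BDS}, which is not used in its proof.

There are three main steps. Section~\ref{sec:drop} saves one dimension by
an obstruction argument with bounded integer cochains.
Section~\ref{sec:add} takes nested coverings of the kind used by Buyalo
and discards some of their members, by a rule which keeps the total speed
in the trees equal to $1$. Section~\ref{sec:val} folds the resulting
trees by a random labelling. Section~\ref{sec:proofs} assembles the
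theorems.

\section{Preliminaries}\label{sec:prelim}

We write $A\doteq B$ if $|A-B|$ is bounded independently of the points
under consideration.

\subsection*{Dimensions}

A family of sets has \emph{$s$-multiplicity at most $m$} if every set of
diameter at most $s$ meets at most $m$ of its members. It is
\emph{$s$-separated} if this holds with $m=1$. We have $\asdim Y\le m$ if
for every $s>0$ the space $Y$ has a cover by uniformly bounded sets with
$s$-multiplicity at most $m+1$. The Nagata dimension satisfies
$\dim_N Y\le m$ if the sets can be chosen of diameter at most $Cs$, with
$C$ independent of $s$. Covers can always be shrunk to partitions. By
\cite[Proposition~2.5]{LS}, $\dim_NY\le m$ is equivalent to the following
statement.

\begin{itemize}
\item[(N)] There is $C$ such that, for every $s>0$, the space $Y$ is
covered by $m+1$ families, each $s$-separated and consisting of sets of
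diameter at most $Cs$.
\end{itemize}

The capacity dimension satisfies $\cdim Y\le m$ if there is $c>0$ such
that, for all small $\tau$, the space $Y$ is covered by $m+1$ disjoint
families of open sets of diameter at most $\tau$, and every ball of
radius $c\tau$ lies in one of the sets. Shrinking or thickening the sets
shows that this is (N) for small $s$. Hence $\cdim Y=\dim_NY$ for bounded
$Y$.

We use the standard facts that $\asdim$ is monotone under quasi-isometric
embeddings and that a product of $n$ metric trees has asymptotic
dimension at most $n$; see \cite{BS}.

\subsection*{Hyperbolic spaces and cones}

Fix $o\in X$. Write $|x|=d(o,x)$ and
$(x|y)=\frac12(|x|+|y|-d(x,y))$. The space $X$ is hyperbolic if, for some
$\delta\ge0$,
\[
(x|z)\ge\min\{(x|y),(y|z)\}-\delta\qquad\text{for all }x,y,z\in X.
\]
This \emph{$\delta$-inequality} extends to $X\cup\partial X$ with a
larger constant. The boundary carries a visual metric, which is
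comparable to $e^{-\kappa(\xi|\xi')}$ for some $\kappa>0$. As in
\cite{Bu}, the space $X$ is \emph{visual} if for every $x\in X$ there is
$\xi_x\in\partial X$ with $(x|\xi_x)\doteq|x|$.

Let $(Z,\rho)$ be a nonempty metric space of diameter at most $1$, and
let $\kappa>0$. The cone $\Con(Z)$ is the set $Z\times[0,\infty)$ with
the metric
\[
d((z,t),(z',t'))=t+t'+\frac2\kappa
\log\bigl(\rho(z,z')+e^{-\kappa\min\{t,t'\}}\bigr).
\]
Up to scaling and the substitution $h=e^{-\kappa t}$, this is the metric
of Bonk and Schramm \cite[Section~7]{BoS}. Put
$\langle z,z'\rangle=-\kappa^{-1}\log\rho(z,z')\in[0,\infty]$ and
\[
d_0((z,t),(z',t'))=t+t'-2\min\{t,t',\langle z,z'\rangle\}.
\]
Then
\begin{equation}\label{eq:cone}
d_0\le d\le d_0+2\kappa^{-1}\log2 .
\end{equation}
Whenever we write $\Con(Z)$, we assume that $Z$ is nonempty and
$\diam Z\le1$.

The next lemma reduces our problems to cones. Part (a) is known
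\cite{BoS,Bu}. Part (b) uses the device of attaching rays, as in
\cite{Pe}.

\begin{lem}\label{lem:reduce}
Let $X$ be hyperbolic.
\begin{enumerate}
\item[(a)] If $X$ is visual, it embeds roughly isometrically in
$\Con(\partial X)$, where $\kappa$ is the parameter of the visual metric.
If $X$ is also geodesic, this map is a rough isometry.
\item[(b)] If $X$ is geodesic, it embeds roughly isometrically in a cone
$\Con(Z)$ with $\asdim\Con(Z)\le\max\{1,\asdim X\}$. If $X$ also has
bounded growth at some scale, then $Z$ can be chosen doubling.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Scale the visual metric to have diameter at most $1$. Apply the
$\delta$-inequality to the chains $x,\xi_x,\xi_y,y$ and
$\xi_x,x,y,\xi_y$, and use $(x|y)\le\min\{|x|,|y|\}$. This gives
$(x|y)\doteq\min\{|x|,|y|,(\xi_x|\xi_y)\}$. By \eqref{eq:cone}, the map
$x\mapsto(\xi_x,|x|)$ is a roughly isometric embedding.

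Suppose that $X$ is geodesic. Given $(\xi,t)$, choose $y\in X$ with
$(y|\xi)\ge t$, and $x\in[o,y]$ with $|x|=t$. The chain $\xi_x,x,y,\xi$
gives $(\xi_x|\xi)\ge t-O(1)$. So $(\xi,t)$ is at bounded distance from
the image of $x$.

(b) Put $\theta=3r_0$ in the bounded growth case, and $\theta=1$
otherwise. Let $Z\subset X$ be a maximal set whose distinct points are at
distance at least $\theta$. Choose $\kappa>0$ with
$e^{\kappa\delta}\le2$. Put $q(z,z')=e^{-\kappa(z|z')}$ for $z\ne z'$,
and $q(z,z)=0$. Then $q(z,z'')\le2\max\{q(z,z'),q(z',z'')\}$. By Frink's
lemma (see \cite[Section~2.2]{BS}), there is a metric $\rho$ on $Z$ with
$q/4\le\rho\le q\le1$.

Let $X^+$ be $X$ with a ray attached at every point of $Z$. Let
$t\mapsto c(z,t)$ run at unit speed along a chosen geodesic $[o,z]$ and
then along the ray at $z$. For $z\ne z'$ we have
\begin{equation}\label{eq:hair}
0\le\min\{t,t',(z|z')\}-\bigl(c(z,t)\,|\,c(z',t')\bigr)\le2\delta .
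\end{equation}
Indeed, for $t\le|z|$ and $t'\le|z'|$, the first inequality follows from
the triangle inequality and the second from two uses of the
$\delta$-inequality. Moving either point out along its ray changes
neither term. Also $d(c(z,t),c(z,t'))=|t-t'|$, and the image of $c$ is
$\theta$-dense. Thus $c\colon\Con(Z)\to X^+$ is a rough isometry, and
$X\subset X^+$ embeds roughly isometrically in $\Con(Z)$.

Take a uniformly bounded partition of $X$ of $s$-multiplicity at most
$m+1$, where $m\ge1$. Add the initial segment $[0,2s]$ of each ray to the
part containing its base point. Cut the rest of the ray into half-open
intervals of length $2s$. A set of diameter at most $s$ which meets one
of these intervals meets at most two parts. Any other set of diameter at
most $s$ meets the same parts as its retraction to $X$. Hence
$\asdim X^+\le\max\{1,\asdim X\}$.

Now assume bounded growth. To show that $Z$ is doubling, it suffices to
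bound, independently of $u>0$, the size of a set $E\subset Z$ whose
distinct points have $\rho$-distance in $[u/2,2u]$. Assume $|E|\ge2$ and
put $t=-\kappa^{-1}\log u$. There is a constant $c_0$ such that
$|(z|z')-t|\le c_0$ for distinct $z,z'\in E$. Let $t_1=t+c_0+\theta$ and
$x_z=c(z,\min\{|z|,t_1\})\in X$.

By \eqref{eq:hair}, the points $x_z$ with $z\in E$ lie in a set of
diameter at most $4c_0+2\theta+4\delta$. Moreover
$d(x_z,x_{z'})\ge\theta$ for distinct $z,z'\in E$ if $|z|$ and $|z'|$ are
both at most $t_1$, or both greater than $t_1$. Since $X$ is geodesic,
bounded growth can be iterated: sets of the above diameter are covered by
a bounded number of $r_0$-balls. Each such ball contains $x_z$ for at
most two points $z\in E$.
\end{proof}

\section{Saving one dimension}\label{sec:drop}

This section proves a quantitative version of the classical formula
$\dim(Z\times[0,1])=\dim Z+1$. As in the classical case, the topological
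input is Hopf's theorem that a self-map of a sphere of degree zero is
null-homotopic. Uniform constants come from a bound on an integer
cochain.

Let $n\ge1$. Let $\Delta\subset\R^{n+1}$ be the standard simplex, with
vertices named $0,\dots,n$. Let $\omega(a_0,\dots,a_n)$ be the sign of
$(a_0,\dots,a_n)$ if this tuple is a permutation of $(0,\dots,n)$, and
$0$ otherwise. We realize a simplicial complex $L$ with vertex set $V$ as
a subset $|L|$ of $\ell^1(V)$. We order $V$ totally and write simplices
as increasing tuples.

\begin{lem}\label{lem:hopf}
For all $n,B\ge1$ there is $\eta>0$ with the following property. Let $L$
be a simplicial complex of dimension at most $n$, and let
$f\colon|L|\to\Delta$ be simplicial. Let $b$ be an integer
$(n-1)$-cochain on $L$ with $|b|\le B$ and
\[
b(\partial\sigma)=\omega(f\sigma)\qquad\text{for every $n$-simplex }\sigma.
\]
Then there is a map $g\colon|L|\to\partial\Delta$ such that:
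\begin{enumerate}
\item[(a)] $g=f$ on every simplex that contains no $(n-1)$-simplex $\tau$
with $b(\tau)\ne0$;
\item[(b)] $\|x-y\|_1\le\eta$ implies $\|g(x)-g(y)\|_\infty<1/(n+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $n=1$, the hypothesis says that $f-b$ takes the same value at the two
ends of each edge. Put $g=1$ on the components of $L$ where $f-b\ge1$,
and $g=0$ on the others. Then (a) holds.

Let $n\ge2$, and write $S=\partial\Delta$. Put $g=f$ on the
$(n-2)$-skeleton. For each $(n-1)$-simplex $\tau$, choose
$g|_\tau\colon\tau\to S$, equal to $f$ on $\partial\tau$, such that the
singular cycle $f|_\tau-g|_\tau$ represents $b(\tau)[S]$. To do this,
pinch off a sphere in the interior of $\tau$ and map it to $S$ with
degree $-b(\tau)$. If $b(\tau)=0$, take $g|_\tau=f|_\tau$.

For an $n$-simplex $\sigma$, the map $f|_{\partial\sigma}$ has degree
$\omega(f\sigma)$. So $g|_{\partial\sigma}$ has degree
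$\omega(f\sigma)-b(\partial\sigma)=0$, and it extends to a continuous map
$\sigma\to S$. If $b$ vanishes on all $(n-1)$-faces of $\sigma$, then
$\omega(f\sigma)=0$. In that case $f(\sigma)\subset S$, and we take $f$
as the extension. This gives (a).

Define the \emph{type} of a simplex to be the list of values of $f$ on
its ordered vertices and of $b$ on its ordered $(n-1)$-faces. There are
finitely many types for given $n$ and $B$. Make each of the above choices
once for each type. Then, for every $n\ge1$, the restrictions of $g$ to
simplices have a common modulus of continuity depending only on $n$ and
$B$.

Finally, let $x,y\in|L|$ with $\|x-y\|_1<2$. Let $w$ be their
coordinatewise minimum, normalized to have sum $1$. Then $w$ shares a
simplex with $x$ and a simplex with $y$. Both $\|x-w\|_1$ and
$\|y-w\|_1$ are at most $\|x-y\|_1$. This gives (b).
\end{proof}

\begin{pro}\label{pro:drop}
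Let $(Z,\rho)$ be a nonempty metric space and let $n\ge1$. Suppose that
there are constants $C,N\ge1$ such that, for every $s>0$, there are a set
$I$ and maps $w_0,\dots,w_N\colon Z\to I$ with the following properties:
\begin{enumerate}
\item[(S1)] $|w_{i-1}(E)\cup w_i(E)|\le n+1$ whenever $\diam E\le s$ and
$1\le i\le N$;
\item[(S2)] $w_i(z)=w_k(z')$ implies $\rho(z,z')\le Cs$;
\item[(S3)] $w_0(Z)\cap w_N(Z)=\emptyset$.
\end{enumerate}
Then $\dim_NZ\le n-1$.
\end{pro}

\begin{proof}
The fibres of the maps $w_0$ show that $\dim_NZ\le n$. Fix $s>0$ and the
corresponding maps $w_i$. We may assume that their images cover $I$. All
constants below are independent of $s$. We shall colour $Z$ with $n+1$
colours, and then change the colouring so that no small set sees all of
them.

\smallskip
\emph{Step 1: a colouring.} By (N), there is a partition $\mathcal P$ of
$Z$ into sets of diameter at most $C_1s$, coloured with $0,\dots,n$, such
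that the parts of each colour are $(2C+3)s$-separated. Let $\ell(z)$ be
the colour of the part containing $z$. For $j\in I$, choose
$p(j)\in\bigcup_iw_i^{-1}(j)$ and put $h(j)=\ell(p(j))$. By (S2),
\begin{equation}\label{eq:p}
\rho(p(w_i(z)),z)\le Cs\qquad\text{for all $i$ and $z$.}
\end{equation}

\emph{Step 2: a finer nerve.} Put $s'=s/(4C)$. The hypothesis at scale
$s'$ gives a partition $V$ of $Z$ into nonempty sets of diameter at most
$s/4$, with $s'$-multiplicity at most $n+1$. For $v\in V$, choose
$z_v\in v$ and put
\[
\psi_v(z)=\max\{0,s'/2-\dist(z,v)\}.
\]
At each point at most $n+1$ of these $1$-Lipschitz functions are nonzero,
and their sum is at least $s'/2$. So
$\varphi=\psi/\|\psi\|_1\colon Z\to\ell^1(V)$ is $C_2/s$-Lipschitz, where
$C_2=32C(n+1)$.

Let $L$ be the complex whose simplices are the nonempty subsets of the
supports of the vectors $\varphi(z)$. Then $\dim L\le n$ and
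$\varphi(Z)\subset|L|$. If $\varphi_v(z)>0$, then $\rho(z,z_v)\le s/2$.
Hence $\{z_v:v\in\sigma\}$ has diameter at most $s$ for every simplex
$\sigma$. Put $u_i(v)=w_i(z_v)$. Let $f\colon|L|\to\Delta$ be the
simplicial map with $f(v)=h(u_N(v))$.

\smallskip
\emph{Step 3: a bounded cochain.} Define an alternating function on
$I^{n+1}$ by
\[
\alpha(j_0,\dots,j_n)=
\begin{cases}
\omega(h(j_0),\dots,h(j_n))&\text{if }j_0,\dots,j_n\in w_N(Z),\\
0&\text{otherwise.}
\end{cases}
\]
Extend it linearly to formal sums of tuples. For an $n$-simplex $\sigma$
of $L$ we have $\alpha(u_N\sigma)=\omega(f\sigma)$, and
$\alpha(u_0\sigma)=0$ by (S3). The usual prism operators
\[
\Pi_i(v_0,\dots,v_m)=\sum_{k=0}^m(-1)^k
(u_{i-1}v_0,\dots,u_{i-1}v_k,u_iv_k,\dots,u_iv_m)
\]
satisfy
$\partial\Pi_i\sigma+\Pi_i\partial\sigma=u_i\sigma-u_{i-1}\sigma$.

By (S1), every $(n+2)$-tuple occurring in $\Pi_i\sigma$ has a repeated
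entry. The function $\alpha\circ\partial$ is alternating, so
$\alpha(\partial\Pi_i\sigma)=0$. For $(n-1)$-simplices $\tau$, define
\[
b(\tau)=\sum_{i=1}^N\alpha(\Pi_i\tau).
\]
Summing the prism identities gives $b(\partial\sigma)=\omega(f\sigma)$.
Also $|b|\le nN$.

If $b(\tau)\ne0$, then all $n+1$ colours occur among the values
$h(u_i(v))$ with $v\in\tau$ and $0\le i\le N$. Let $g$ and $\eta$ be
given by Lemma~\ref{lem:hopf} with $B=nN$.

\smallskip
\emph{Step 4: recolouring.} Let $\ell'(z)$ be the index of a largest
coordinate of $g(\varphi(z))$. We claim that there is a point $y(z)$ with
\[
\ell(y(z))=\ell'(z),\qquad\rho(y(z),z)\le(C+1)s .
\]
Let $\sigma$ be the support of $\varphi(z)$. By \eqref{eq:p}, it is
enough to show that $\ell'(z)=h(u_i(v))$ for some $i$ and some
$v\in\sigma$. If $\sigma$ contains a simplex $\tau$ with $b(\tau)\ne0$,
then every colour has this form. Otherwise
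$g(\varphi(z))=f(\varphi(z))$, so $\ell'(z)=h(u_N(v))$ for some
$v\in\sigma$. This proves the claim.

Let $P(z)\in\mathcal P$ be the part containing $y(z)$. The fibres of $P$
partition $Z$ into sets of diameter at most $(C_1+2C+2)s$. Put
$\lambda=\min\{1,\eta/C_2\}$, and let $E$ be a nonempty set of diameter
at most $\lambda s$.

Pick $z\in E$. Some coordinate of $g(\varphi(z))\in\partial\Delta$ is
zero. By Lemma~\ref{lem:hopf}(b), this coordinate of $g\circ\varphi$ is
less than $1/(n+1)$ throughout $E$, so it is never a largest one. Thus
$\ell'$ takes at most $n$ values on $E$. If $z,z'\in E$ and
$\ell'(z)=\ell'(z')$, then $y(z)$ and $y(z')$ have the same colour and
are at distance at most $(2C+3)s$. Hence $P(z)=P(z')$.

So the fibres of $P$ have $\lambda s$-multiplicity at most $n$. Since $s$
was arbitrary, $\dim_NZ\le n-1$.
\end{proof}

\begin{cor}\label{cor:drop}
If $n\ge1$ and $\asdim\Con(Z)\le n$, then $\dim_NZ\le n-1$.
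\end{cor}

\begin{proof}
Take a partition $I$ of $\Con(Z)$ into sets of diameter at most $D$, with
$(1+2\kappa^{-1}\log2)$-multiplicity at most $n+1$. Fix an integer $N>D$
and put $C=e^{\kappa(N+D/2)}$.

If $s\le e^{-\kappa N}$, write $s=e^{-\kappa(t+N)}$ with $t\ge0$. Let
$w_i(z)$ be the part containing $(z,t+i)$. If $\diam E\le s$, then
$\langle z,z'\rangle\ge t+N$ on $E$. So $d_0\le1$ on
$E\times\{t+i-1,t+i\}$, and (S1) follows from \eqref{eq:cone}. If
$w_i(z)=w_k(z')$, then $2t-2\langle z,z'\rangle\le D$ and $|i-k|\le D$.
These inequalities give (S2) and (S3).

If $s>e^{-\kappa N}$, use the constant maps $w_i\equiv i$. They satisfy
(S1)--(S3), because $n\ge1$ and $\diam Z\le1\le Cs$.
\end{proof}

\begin{rem}
The same argument, applied to the points $(z,is)$, gives
$\dim_N(Z\times\R)\ge\dim_NZ+1$ for every nonempty metric space $Z$. With
the product inequality of \cite{LS}, equality follows. Dranishnikov and
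Smith \cite{DS} proved the large-scale analogue for a class of spaces
that includes finitely generated groups.
\end{rem}

\section{The embedding with additive error}\label{sec:add}

\begin{pro}\label{pro:add}
If $n\ge1$ and $\dim_NZ\le n-1$, then $\Con(Z)$ embeds roughly
isometrically in a product of $n$ simplicial trees.
\end{pro}

We start from nested coverings, as in \cite{Bu,LS}. We include a proof of
the version that we need.

\begin{lem}\label{lem:cells}
There are an integer $R\ge1$ and an indexed family of nonempty subsets of
$Z$, called \emph{cells}, each with a \emph{level} $j\ge1$ and a
\emph{colour} $a\in\{1,\dots,n\}$, such that the following hold for
$r=e^{-\kappa R}$.
\begin{enumerate}
\item[(C1)] The cells of level $j$ cover $Z$ and have diameter at most
$r^j$. Those of any one colour are $r^{j+1}$-separated.
\item[(C2)] If two distinct cells of the same colour meet, then the one
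of larger level is contained in the other.
\item[(C3)] If $\rho(z,z')\le r^k$, then in each colour at most one cell
of level less than $k$ contains exactly one of $z,z'$.
\end{enumerate}
\end{lem}

Cells with different levels or colours are regarded as distinct, even if
they are equal as sets.

\begin{proof}
By (N), there is $\gamma\in(0,1]$ such that, for every $u>0$, the space
$Z$ is covered by $n$ families, each $\gamma u$-separated and consisting
of nonempty sets of diameter at most $u/2$. Choose $R$ with
$r\le\gamma/12$. Let $\mathcal B^1_j,\dots,\mathcal B^n_j$ be such
families for $u=r^j$.

Fix a colour $a$. For $B\in\mathcal B^a_j$, put
$B^+=\{z:\dist(z,B)\le2r^{j+1}\}$, and give this set the level $j$. A
\emph{cluster} is a nonempty finite collection of the sets $B^+$ whose
intersection graph is connected.

We claim that the union of a cluster with all levels at least $k$ has
diameter at most $r^k$. Fix an upper bound for the levels and use
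downward induction on $k$; above that bound the claim is vacuous.
Removing the members of level $k$ leaves subclusters whose unions have
diameter at most $r^{k+1}$. Suppose there were two members of level $k$.
Then some two distinct members $B^+,B'^+$ of level $k$ would meet each
other or a common subcluster. This would give
$\dist(B,B')\le5r^{k+1}<\gamma r^k$, which is impossible. So there is at
most one member of level $k$, and the diameter is at most
$r^k/2+4r^{k+1}+2r^{k+1}\le r^k$. The claim follows.

For $B\in\mathcal B^a_j$, define the cell $U(B)$, of level $j$ and colour
$a$, as the union of $B$ and all clusters that meet $B$ and have all
levels greater than $j$. It lies in the closed $r^{j+1}$-neighbourhood of
$B$. This gives (C1). It also shows that the closed
$r^{j+1}$-neighbourhood of $U(B)$ lies in $B^+$.

Let $V$ be a cell of colour $a$ and level less than $j$. By the
definition of $V$, the set $B^+$ is either contained in $V$ or disjoint
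from it. This gives (C2). For (C3), suppose that $j<k$ and that $U(B)$
contains exactly one of $z,z'$. By (C1), no other cell of colour $a$ and
level $j$ contains either point. Both points lie in $B^+$, so every cell
of colour $a$ and smaller level contains both or neither.
\end{proof}

A point lies in between $j$ and $nj$ cells of level at most $j$. Trees
built from all the cells therefore give a multiplicative error. We keep
only some of the cells, and call these \emph{marked}.

Write $m_j(z)$ for the number of marked cells, of all colours, that have
level at most $j$ and contain $z$. Thus $m_0=0$. The marking is defined
by induction on $j\ge1$:
\begin{center}
\emph{a cell $U$ of level $j$ is marked if and only if
$m_{j-1}(z)\le j-1$ for some $z\in U$.}
\end{center}

\begin{lem}\label{lem:mark}
For all $z\in Z$ and $j\ge0$, we have $j\le m_j(z)\le j+2n-1$.
\end{lem}

\begin{proof}
We use induction on $j$; the case $j=0$ is clear. If $m_{j-1}(z)\ge j$,
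the lower bound holds. Otherwise $m_{j-1}(z)=j-1$. Then every cell of
level $j$ containing $z$ is marked, and there is at least one such cell.
So again $m_j(z)\ge j$.

If no marked cell of level $j$ contains $z$, the upper bound follows from
the induction hypothesis. Otherwise such a cell also contains a point
$z'$ with $m_{j-1}(z')\le j-1$. Since $\rho(z,z')\le r^j$, property (C3)
gives $m_{j-1}(z)\le j-1+n$. At most $n$ cells of level $j$ contain $z$,
so $m_j(z)\le j-1+2n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:add}]
The vertices of the tree $T_a$ are a root and the marked cells of colour
$a$. To define the parent of a cell $U$, consider the marked cells of
colour $a$ and smaller level that contain $U$. The parent is the one of
largest level, or the root if there are none. By (C1) and (C2), these
cells are exactly the proper ancestors of $U$ other than the root.

Let $\Omega=Z\times\{0,1,2,\dots\}$. For $p=(z,j)\in\Omega$, let $M(p)$
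be the set of marked cells of level at most $j$ that contain $z$. Let
$F_a(p)$ be the cell of colour $a$ and largest level in $M(p)$, or the
root if there is none. The cells of colour $a$ in $M(p)$ are exactly the
non-root vertices on the path from the root to $F_a(p)$. So the
pseudometric
\[
d_F(p,q):=\sum_{a=1}^nd(F_a(p),F_a(q))
\]
equals $|M(p)|+|M(q)|-2|M(p)\cap M(q)|$.

For $p=(z,j)$ and $q=(z',j')$, let $k=k(p,q)\ge0$ be the largest integer
with $k\le\min\{j,j'\}$ and $\rho(z,z')\le r^k$. By (C1), every cell in
$M(p)\cap M(q)$ has level at most $k$. By (C3), all but at most $n$ of
the cells of $M(p)$ of level less than $k$ belong to $M(q)$.
Lemma~\ref{lem:mark} therefore gives
\[
k-1-n\le|M(p)\cap M(q)|\le k+2n-1 .
\]
Applying the same lemma to $|M(p)|$ and $|M(q)|$, we get
\begin{equation}\label{eq:dF}
\bigl|d_F(p,q)-(j+j'-2k(p,q))\bigr|\le6n .
\end{equation}

Now send $(z,t),(z',t')\in\Con(Z)$ to $p=(z,\lfloor t/R\rfloor)$ and
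$q=(z',\lfloor t'/R\rfloor)$. Then
$k(p,q)=\lfloor\min\{t,t',\langle z,z'\rangle\}/R\rfloor$. By
\eqref{eq:cone} and \eqref{eq:dF},
\begin{equation}\label{eq:scale}
R\,d_F(p,q)\doteq d((z,t),(z',t')).
\end{equation}
Subdividing every edge of every $T_a$ into $R$ edges of length $1$
finishes the proof.
\end{proof}

\section{Trees of bounded valence}\label{sec:val}

\begin{pro}\label{pro:val}
Let $Z$ be doubling with $\dim_NZ\le n-1$. Then the conclusion of
Theorem~\ref{C}(i) holds for $\Con(Z)$.
\end{pro}

We label the vertices of the trees $T_a$ from a finite alphabet, and send
each vertex to the word read on the way from the root. The choice of
labels is modelled on the construction of nonrepetitive colourings in
\cite{AGHR}.

We use the Lov\'asz local lemma \cite[Lemma~5.1.1]{AS} in the following
form. Consider finitely many events, each determined by a finite subset
of a family of independent random variables. Write $A\sim A'$ if
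$A\ne A'$ and their subsets meet. Suppose that numbers $x_A\in[0,1)$
satisfy $\Pr(A)\le x_A\prod_{A'\sim A}(1-x_{A'})$ for every $A$. Then
with positive probability none of the events occurs.

\begin{proof}
Keep the notation of Section~\ref{sec:add}, with the trees not
subdivided. For each cell $U$ of level $j$, choose $z_U\in U$ and put
$p_U=(z_U,j)$.

\smallskip
\emph{Counting.} There is an integer $\Gamma\ge2$ such that, for every
cell $U$ and every integer $t\ge1$, at most $\Gamma^t$ cells $V$ satisfy
$d_F(p_U,p_V)\le t$. Indeed, by \eqref{eq:dF}, the level $j'$ of such a
cell differs from that of $U$ by at most $t+6n$, and
$\rho(z_U,z_V)\le r^{j'-t-6n}$. For a fixed level $j'$ and colour, the
points $z_V$ are more than $r^{j'+1}$ apart. The doubling property bounds
their number by an exponential function of $t$.

\smallskip
\emph{Labelling.} Fix an integer $K\ge6n/\eps$ and put $Q=9\Gamma^{2K}$.
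A \emph{twin of length $m\ge1$} is a pair of disjoint sequences
$(U_1,\dots,U_m)$ and $(V_1,\dots,V_m)$ of marked cells of one colour
such that:
\begin{itemize}
\item in both sequences, each term is the parent of the next;
\item the $2m$ points $p_{U_i},p_{V_i}$ have mutual $d_F$-distances at
most $Km$.
\end{itemize}
Label the marked cells independently and uniformly from
$\{1,\dots,Q\}$. Call a twin \emph{bad} if $U_i$ and $V_i$ have the same
label for every $i$. This event has probability $Q^{-m}$.

A twin is determined by $m$, $U_m$ and $V_m$. So a given cell lies in at
most $\Gamma^{2Km}$ twins of length $m$. Give a twin $A$ of length $m$
the weight $x_A=(4\Gamma^{2K})^{-m}$. The weights of the twins containing
a given cell sum to at most $\sum_{m\ge1}4^{-m}=1/3$. Hence
\[
x_A\prod_{A'\sim A}(1-x_{A'})\ge(4\Gamma^{2K})^{-m}(2/3)^{2m}=Q^{-m}.
\]
By the local lemma, for every finite set of twins there is a labelling
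for which none of them is bad. The space of labellings is compact, so
there is a labelling with no bad twin. Fix one.

\smallskip
\emph{Distances.} Let $W$ be the rooted tree of finite words in
$\{1,\dots,Q\}$. Let $G_a(p)\in W$ be the word of labels along the path
from the root of $T_a$ to $F_a(p)$. Fix $p=(z,j)$, $q=(z',j')$ and a
colour $a$. Put $k=k(p,q)$ and $D=d_F(p,q)$.

Let $U_1,U_2,\dots$ and $V_1,V_2,\dots$ be the vertices on the paths to
$F_a(p)$ and $F_a(q)$ after their last common vertex. Let $m\ge0$ be the
length of the longest common prefix of the two sequences of labels. Then
\[
d(G_a(p),G_a(q))=d(F_a(p),F_a(q))-2m .
\]

Each of the cells $U_i,V_i$ belongs to exactly one of $M(p),M(q)$. If its
level is less than $k$, it therefore contains exactly one of $z,z'$. By
(C3), at most one of these cells has level less than $k$. Levels increase
along both sequences, so $U_i$ and $V_i$ have level at least $k$ for
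$i\ge2$.

If $U\in M(p)$ has level $l\ge k$, then $k(p_U,p)=l$. By \eqref{eq:dF},
\[
d_F(p_U,p)\le j-l+6n\le j-k+6n\le D+12n .
\]
The same holds with $q$ in place of $p$. So the points
$p_{U_i},p_{V_i}$ with $i\ge2$ have mutual distances at most $3D+24n$.
If $K(m-1)\ge3D+24n$, then $(U_2,\dots,U_m)$ and $(V_2,\dots,V_m)$ form a
bad twin. Therefore $m\le1+(3D+24n)/K$. Summing over the colours gives
\[
\Bigl(1-\frac{6n}K\Bigr)D-2n-\frac{48n^2}K
\le\sum_{a=1}^nd(G_a(p),G_a(q))\le D .
\]
Subdivide each edge of $W$ into $R$ edges of length $1$. The result is a
subtree of the regular tree of valence $Q+1$. The proposition now follows
from \eqref{eq:scale}.
\end{proof}

To obtain binary trees, encode the $Q$ letters by distinct binary words
of a common length $l$. This multiplies distances in $W$ by $l$, up to an
additive error of at most $2l$.

\section{Proofs of the theorems}\label{sec:proofs}

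\subsection{The embeddings and the dimension formula}

\begin{proof}[Proof of Theorem~\ref{A}, except $(3)\Rightarrow(4)$]
Assume (1). By Lemma~\ref{lem:reduce}(b), $X$ embeds roughly
isometrically in a cone $\Con(Z)$ of asymptotic dimension at most $n$.
Corollary~\ref{cor:drop} gives $\dim_NZ\le n-1$, and
Proposition~\ref{pro:add} gives (3). The implications
$(3)\Rightarrow(2)\Rightarrow(1)$ are standard. The implication
$(4)\Rightarrow(1)$ is Wright's theorem \cite{Wr} that the asymptotic
dimension of a finite-dimensional CAT(0) cube complex is at most its
dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Part (i) follows from Lemma~\ref{lem:reduce}(a) and
Proposition~\ref{pro:add}. It implies $\asdim X\le\cdim\partial X+1$. If
$X$ is geodesic, it is roughly isometric to $\Con(\partial X)$. This cone
contains a ray, so its asymptotic dimension is at least $1$.
Corollary~\ref{cor:drop} gives the reverse inequality.
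\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(i)]
Under either hypothesis, Lemma~\ref{lem:reduce} and
Corollary~\ref{cor:drop} give a roughly isometric embedding of $X$ in
$\Con(Z)$, with $Z$ doubling and $\dim_NZ\le n-1$. Apply
Proposition~\ref{pro:val}.
\end{proof}

\subsection{Cube complexes}

For the rest of the paper, $X$ is geodesic and hyperbolic, and
$f=(f_a)\colon X\to T_1\times\dots\times T_n$ is a roughly isometric
embedding in a product of simplicial trees, with error $C$. We may assume
that $f$ takes values in the vertex set $P$ of the product. Let $\mu$ be
the coordinatewise median on $P$. It is $1$-Lipschitz in each variable.

If $y$ lies on a geodesic $[x,x']$, then
\[
\sum_a\bigl(d(f_ax,f_ay)+d(f_ay,f_ax')-d(f_ax,f_ax')\bigr)\le3C,
\]
and every summand is nonnegative. Hence:
\begin{enumerate}
\item[(M1)] $f_a(y)$ lies within $2C$ of $[f_a(x),f_a(x')]$.
\end{enumerate}
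In a tree, a point within distance $A$ of all three sides of a triangle
is within $A$ of its median. So (M1) implies:
\begin{enumerate}
\item[(M2)] If $m$ is within bounded distance of all three sides of a
geodesic triangle $xyz$, then $f(m)$ is within bounded distance of
$\mu(f(x),f(y),f(z))$.
\end{enumerate}
By hyperbolicity, every geodesic triangle has such a point $m$.

The passage from (M2) to a cube complex follows ideas of Bowditch,
Fioravanti and Hagen--Petyt; see \cite{HP,Pe}. We give a direct argument,
which keeps the error additive.

\begin{proof}[Proof of Theorem~\ref{A}, $(3)\Rightarrow(4)$]
Call a subset of $P$ connected if it induces a connected subgraph. Let
$Y$ be the set of vertices within $C+1$ of $f(X)$. It is connected
because $X$ is geodesic. For $Y'\subset P$, put
$J(Y')=\mu(Y'\times Y'\times Y')\supset Y'$. If $Y'$ is connected, so is
$J(Y')$. Thus $\widehat Y=\bigcup_kJ^k(Y)$ is connected and closed under
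$\mu$.

Given distinct $u,v\in\widehat Y$, apply $\mu(u,v,\cdot)$ to a path from
$u$ to $v$ in $\widehat Y$. The first vertex of the image other than $u$
is a neighbour of $u$ in $\widehat Y$ that is closer to $v$. By
induction, $\widehat Y$ induces an isometrically embedded subgraph of the
product. This subgraph is therefore a median graph, and so it is the
$1$-skeleton of a CAT(0) cube complex \cite{Ch}. Two edges at a vertex
can span a square only if they come from different factors. So the
dimension is at most $n$.

By (M2), each $J^k(Y)$ lies in a bounded neighbourhood of $f(X)$. It
remains to prove that $\widehat Y\subset J^{n+1}(Y)$.

Fix $v\in\widehat Y$ and put $S_a=\{u\in P:u_a=v_a\}$. A \emph{halfspace}
is either $P$ or the preimage in $P$ of one side of an edge of a factor.
Call $A\subset P$ \emph{convex} if $\mu(A\times A\times P)\subset A$.
Halfspaces, their complements, the sets $S_a$, and intersections of these
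are convex. A union of two convex sets is closed under $\mu$. It follows
that $Y$ meets $H\cap H'$ for any two halfspaces $H,H'$ containing $v$.
We use the following observation.

\begin{itemize}
\item[$(*)$] Let $Y'$ be connected and $A$ convex. If $Y'$ meets
$A\cap H$ for every halfspace $H$ containing $v$, then $J(Y')$ meets
$A\cap S_a$ for every $a$.
\end{itemize}

Indeed, the projection of $Y'\cap A$ to $T_a$ is nonempty and does not
lie in a single component of $T_a\setminus\{v_a\}$. So there are
$y,y'\in Y'\cap A$ with $v_a\in[y_a,y'_a]$. Apply $\mu(y,y',\cdot)$ to a
path from $y$ to $y'$ in $Y'$. The result is a path from $y$ to $y'$ in
$J(Y')\cap A$, and it must meet $S_a$.

By $(*)$, the set $J(Y)$ meets $H'\cap S_a$ for every $a$ and every
halfspace $H'$ containing $v$. By $(*)$ again, $J^2(Y)$ meets
$S_a\cap S_b$ for all $a,b$. Suppose that $k\ge2$ and that $J^k(Y)$ meets
every intersection of $k$ of the sets $S_a$. Given $k+1$ of these sets,
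omit three different ones in turn, and choose a point of $J^k(Y)$ in each
of the three resulting intersections. The median of these points lies in
all $k+1$ sets. By induction, $J^{n+1}(Y)$ meets
$S_1\cap\dots\cap S_n=\{v\}$.
\end{proof}

\subsection{Locally finite trees do not suffice}

\begin{proof}[Proof of Theorem~\ref{C}(ii)]
Suppose that $X$ is proper and that all the trees $T_a$ are locally
finite. We show that $\dim\partial X\le0$. Root $T_a$ at $f_a(o)$. For
$\xi\in\partial X$, choose a geodesic ray $c_\xi$ from $o$ to $\xi$. Let
$E_a$ be the set of $\xi$ for which $f_a\circ c_\xi$ is unbounded. Then
$\partial X=E_1\cup\dots\cup E_n$.

Fix $a$ and write $h_\xi(t)=|f_a(c_\xi(t))|$. By (M1),
\[
\bigl(f_a(c_\xi(t))\,|\,f_a(c_\xi(u))\bigr)\ge h_\xi(t)-2C
\qquad\text{for }u\ge t .
\]
So for $\xi\in E_a$ we have $h_\xi(t)\to\infty$, and $f_a(c_\xi(t))$
converges to an end $\beta(\xi)\in\partial T_a$.

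Let $\xi,\xi'\in E_a$ be distinct. For large $u$, the point
$c_\xi((\xi|\xi'))$ is within uniformly bounded distance of all three
sides of a triangle with vertices $o,c_\xi(u),c_{\xi'}(u)$. By (M2),
\begin{equation}\label{eq:ends}
(\beta(\xi)|\beta(\xi'))\doteq h_\xi\bigl((\xi|\xi')\bigr).
\end{equation}
The right side is finite, and it tends to infinity as $\xi'\to\xi$. Thus
$\beta\colon E_a\to\partial T_a$ is injective and continuous.

We claim that $E_a$ is closed. Let $\xi_i\in E_a$ converge to $\xi$, with
$\xi_i\ne\xi$, and put $t_i=(\xi_i|\xi)$. Since $T_a$ is locally finite,
$\partial T_a$ is compact. Passing to a subsequence, we may assume that
$\beta(\xi_i)$ converges and that $t_{i+1}-t_i\to\infty$. The
$\delta$-inequality gives $(\xi_i|\xi_{i+1})\doteq t_i$. So
$c_{\xi_i}((\xi_i|\xi_{i+1}))$ is within bounded distance of
$c_\xi(t_i)$. By \eqref{eq:ends},
\[
h_\xi(t_i)\doteq(\beta(\xi_i)|\beta(\xi_{i+1}))\to\infty .
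\]
Hence $\xi\in E_a$, as claimed.

Each $E_a$ is therefore compact and homeomorphic to a subset of
$\partial T_a$, so $\dim E_a\le0$. A compact metric space that is a
finite union of closed sets of dimension at most $0$ has dimension at
most $0$. Thus $\dim\partial X\le0$.
\end{proof}

\begin{thebibliography}{AGHR}

\bibitem[AGHR]{AGHR} N.~Alon, J.~Grytczuk, M.~Ha\l uszczak and
O.~Riordan, \emph{Nonrepetitive colorings of graphs}, Random Structures
Algorithms 21 (2002).

\bibitem[AS]{AS} N.~Alon and J.~Spencer, \emph{The Probabilistic Method},
Wiley.

\bibitem[BoS]{BoS} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov
hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

\bibitem[Bu]{Bu} S.~Buyalo, \emph{Capacity dimension and embedding of
hyperbolic spaces into the product of trees}, arXiv:math/0505429.

\bibitem[BDS]{BDS} S.~Buyalo, A.~Dranishnikov and V.~Schroeder,
\emph{Embedding of hyperbolic groups into products of binary trees},
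Invent. Math. 169 (2007), 153--192.

\bibitem[BL]{BL} S.~Buyalo and N.~Lebedeva, \emph{Dimension of locally
and asymptotically self-similar spaces}, arXiv:math/0509433.

\bibitem[BS]{BS} S.~Buyalo and V.~Schroeder, \emph{Elements of Asymptotic
Geometry}, European Mathematical Society, 2007.

\bibitem[CD]{CD} I.~Chatterji and C.~Dru\c tu, \emph{Median geometry for
spaces with measured walls and for groups}, Math. Ann. 393 (2025),
2925--2952.

\bibitem[Ch]{Ch} V.~Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv.
in Appl. Math. 24 (2000).

\bibitem[DS]{DS} A.~Dranishnikov and J.~Smith, \emph{On asymptotic
Assouad--Nagata dimension}, Topology Appl. 154 (2007).

\bibitem[HP]{HP} M.~Hagen and H.~Petyt, \emph{Projection complexes and
quasimedian maps}, Algebr. Geom. Topol. 22 (2022).

\bibitem[HW]{HW} F.~Haglund and D.~Wise, \emph{A combination theorem for
special cube complexes}, Ann. of Math. 176 (2012).

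\bibitem[Hu]{Hu} D.~Hume, \emph{Embedding mapping class groups into a
finite product of trees}, Groups Geom. Dyn. 11 (2017).

\bibitem[Ke]{Ke} A.~Kerr, \emph{Tree approximation in quasi-trees},
arXiv:2012.10741.

\bibitem[LS]{LS} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res.
Not. 2005, no.~58.

\bibitem[MS]{MS} J.~Mackay and A.~Sisto, \emph{Embedding relatively
hyperbolic groups in products of trees}, Algebr. Geom. Topol. 13 (2013);
arXiv:1207.3008.

\bibitem[MT]{MT} V.~Metaftsis and P.~Tselekidis, \emph{On optimal
multiplicity constants for asymptotic dimension of hyperbolic spaces},
arXiv:2612.05506.

\bibitem[Pe]{Pe} H.~Petyt, \emph{Mapping class groups are quasicubical},
arXiv:2112.10681.

\bibitem[Wr]{Wr} N.~Wright, \emph{Finite asymptotic dimension for CAT(0)
cube complexes}, Geom. Topol. 16 (2012).

\end{thebibliography}
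\end{document}
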